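\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Sym{{\cal S}}

\begin{document}

\title{On the least Gaussian volume of symmetric Hamiltonian
deformations of the Clifford torus in ${\mathbb C}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction and main results}

In this article we solve, for all even $n$, the Gaussian counterpart of
Oh's volume minimization problem for the Clifford torus in $\C^n$. The
infimum of the Gaussian volume over centrally symmetric Hamiltonian
deformations of this torus equals $2^{n/2}$, and so does the infimum of
the entropy. The Clifford torus itself exceeds this value by the factor
$(\pi/e)^{n/2}$.

Let $\C^n$ carry the Euclidean metric and the form
$\omega=\sum dx_j\wedge dy_j$. For an $n$-dimensional submanifold $L$, a
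point $p\in\C^n$ and $t>0$ put
$$
F_{p,t}(L)=(2\pi t)^{-n/2}\int_L e^{-|z-p|^2/2t}\,d{\rm vol}.
$$
The number $F(L)=F_{0,1}(L)$ is called the Gaussian volume of $L$, and
$\lambda(L)=\sup_{p,t}F_{p,t}(L)$ is called its entropy [1]. The
critical points of $F$ are the self-shrinkers of the mean curvature
flow. One of them is the Clifford torus
$$
T^n=\{|z_1|=\dots=|z_n|=1\},\qquad F(T^n)=\lambda(T^n)=(2\pi/e)^{n/2}.
$$

Translations are Hamiltonian and make $F$ arbitrarily small, so the
minimization problem needs a constraint. We use central symmetry. A
Hamiltonian diffeomorphism is called symmetric if it is generated by a
compactly supported Hamiltonian with $H_t(-z)=H_t(z)$. Such a
diffeomorphism commutes with $z\mapsto -z$ and fixes the origin. By
$\Sym_n$ we denote the set of images of $T^n$ under symmetric
Hamiltonian diffeomorphisms. Cutting off Hamiltonians outside a large
ball, one sees that $\Sym_n$ is invariant under $U(n)$ and that
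$L\times L'\in\Sym_{n+n'}$ for $L\in\Sym_n$, $L'\in\Sym_{n'}$.

\begin{theorem}
For every $n$ and every $L\in\Sym_n$ we have $F(L)\ge 2^{n/2}$.
\end{theorem}

\begin{theorem}
For every even $n$ and every $\varepsilon>0$ there is $L\in\Sym_n$ with
$\lambda(L)<2^{n/2}+\varepsilon$. Hence for even $n$
$$
\inf_{L\in\Sym_n}F(L)=\inf_{L\in\Sym_n}\lambda(L)=2^{n/2}.
$$
\end{theorem}

For odd $n$ we determine these infima only up to the factor
$\sqrt{\pi/e}<1.08$ (Example 2).

Oh [2] conjectured that products of circles in $\C^n$ and the Clifford
torus in $\C P^n$ minimize the ordinary volume in their Hamiltonian
isotopy classes. For $n\ge3$ this fails for most products with unequal
radii, see Iriyeh and Ono [3]. A proof for the Clifford torus in
$\C P^2$ was recently proposed by Luo, Ma and Yin [4]. Our theorems do
not decide the unweighted conjecture for $T^n$.

The earlier results on the Gaussian problem that we know of are local.
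Lee and Lue [5] and Li and Zhang [6] studied the second variation of $F$
at Lagrangian self-shrinkers. The torus $T^n$ is stable to second order
under Hamiltonian variations, modulo translations and dilations [6].
Evans, Lotay and Schulze [7] discovered that $T^2$ is nevertheless not a
local minimum of the entropy in its Hamiltonian class. Theorems 1 and 2
show how far the entropy can decrease under symmetric deformations. For
deformations without symmetry they give only the upper bound on the
infimum.

In the proof of Theorem 1 we use the Lagrangian submanifolds
$$
Q_m=\{e^{i\alpha}x:\ \alpha\in\R,\ x\in\R^m,\ |x|^2=m\}\subset\C^m .
$$
For odd $m$ these are the embedded generalized Klein bottles of
[8, Example 2]. The symplectic part of the argument is the following
lemma.

\begin{lemma}
Let $N$ be even, let $m\ge3$ be odd and let $L\in\Sym_N$. Every
Lagrangian linear subspace of $\C^{N+m}$ transverse to $L\times Q_m$
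meets it in at least $2^{N/2+1}$ points.
\end{lemma}

The idea of combining an intersection bound with a Crofton formula is
due to Kleiner and Oh [9], and Goldstein [10] applied it to the Clifford
torus in $\C P^n$. Lemma 1 is a relative of Alston's computation [11] of
the Floer homology of that torus with $\R P^n$. Linear subspaces do not
distinguish one scale from another. The role of the factor $Q_m$ with
large $m$ is to single out the scale $t=1$. The resulting losses are
polynomial in the dimension, and they disappear when we pass to high
Cartesian powers of $L$.

The tori of Theorem 2 are products of $SO(2)$-invariant tori in $\C^2$
which look like two planes joined by a small neck. Such necks also occur
in the mean curvature flow of these tori, see [12, 13].

We prove Lemma 1 in Section 2, Theorem 1 in Section 3 and Theorem 2 in
Section 4. Each of the last two sections ends with an example.

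\section{Proof of Lemma 1}

For $m\ge3$ the group $\pi_1(Q_m)=\Z$ is generated by a loop
$e^{i\alpha}x(\alpha)$, $0\le\alpha\le\pi$, with $x(\pi)=-x(0)$. This
loop bounds symplectic area $\pi m/2$. The tangent plane of $Q_m$ is
$e^{i\alpha}(i\R x\oplus x^\perp)$, so the Maslov index of the loop is
$m$. If $\alpha_1,\dots,\alpha_m$ are distinct modulo $\pi$, then the
subspace
$$
\Pi_m=e^{i\alpha_1}\R\times\dots\times e^{i\alpha_m}\R \eqno{(1)}
$$
meets $Q_m$ transversally in exactly $2m$ points, two on each coordinate
axis.

Let $K=T^N\times Q_m$ and $\Pi_0=\R^N\times\Pi_m$, where $N=0$ is
allowed. On $\pi_2(\C^{N+m},K)$ the area equals $\pi/2$ times the Maslov
index. A holomorphic disc with boundary on $K$ is a product of discs.
Hence a non-constant one has index at least $2$. The discs of index $2$
are the coordinate discs. They are regular, and $N$ of them pass through
each point of $K$.

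We recall Oh's construction [14] of monotone Floer homology over $\Z_2$,
keeping track of the involution $\iota(z)=-z$. Let $\Pi$ be the image of
$\Pi_0$ under a symmetric Hamiltonian diffeomorphism, transverse to $K$.
Take $\iota$-invariant compatible almost complex structures $J_t$,
$0\le t\le1$, with $J_0=i$, whose metrics are uniformly equivalent to
the Euclidean one. The space $CF(K,\Pi)$ has the basis $K\cap\Pi$. The
operator $\partial$ counts $J_t$-holomorphic strips $u(s,t)$ of index
$1$ with $u(s,0)\in K$ and $u(s,1)\in\Pi$.

Since $\Pi$ is contractible, the ends and the index of a strip determine
its area, and no discs bubble off on $\Pi$. Strips of bounded area stay
in a compact set by the monotonicity lemma [15]. The bubbles on $K$ are
the holomorphic discs described above, because $J_0=i$. In particular
there are no bubbles of index $1$, although $K$ may have classes of this
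index.

Regularity can be achieved with invariant $J_t$. Indeed, the only fixed
point of $\iota$ is $0\notin K$. So a strip $u$ and the strip $-u$ have
different limits as $s\to+\infty$, and they are not translates of each
other. For non-constant $u$ there is therefore an open dense set of
points $(s,t)$ at which $\partial_su\ne0$ and $u(s,t)$ belongs neither
to $u(\R\setminus\{s\},t)$ nor to $-u(\R,t)$. Near such a point an
invariant perturbation of $J_t$ can be prescribed freely, and the usual
transversality argument applies (see [16] and, for involutions,
[17, Section 5c]). The data for continuation maps and their homotopies
depend on both $s$ and $t$. For them one only needs points with
$u(s,t)\ne0$, and these exist near $t=0$. Throughout we keep $K$ and
$J_0$ fixed and move only $\Pi$.

The standard arguments now give $\partial^2=N\cdot{\rm id}=0$, and all
continuation maps and chain homotopies commute with $\iota$. They
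descend to the quotient complex
$$
\overline{CF}(K,\Pi)=CF(K,\Pi)/(1+\iota)CF(K,\Pi),
$$
whose homology is thus independent of $\Pi$. Since $\iota$ acts freely
on $K\cap\Pi$, we get
$$
\#(K\cap\Pi)\ge 2\dim H\big(\overline{CF}(K,\Pi_0)\big). \eqno{(2)}
$$

We first find the complex for $N=0$.

\begin{lemma}
For odd $m\ge3$ the complex $C=CF(Q_m,\Pi_m)$ has a basis
$x_j,\iota x_j$, $j\in\Z_m$, with $\partial x_j=(1+\iota)x_{j-1}$.
\end{lemma}

{\sc Proof.} The Maslov index defines a $\Z_m$-grading on $C$, in which
$\partial$ has degree $-1$. The involution shifts this grading by a
constant, which is zero because $m$ is odd. The complex $C$ is acyclic,
since $\Pi_m$ can be moved off $Q_m$ by a non-symmetric Hamiltonian
isotopy.

Multiplication by $1+\iota$ identifies $\overline C=C/(1+\iota)C$ with
$(1+\iota)C$. From the exact sequence
$0\to\overline C\to C\to\overline C\to0$ we obtain an isomorphism
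$H(\overline C)\to H(\overline C)$ of degree $-1$. So $H(\overline C)$
has the same dimension in each of the $m$ degrees. It is not zero,
because $\dim\overline C=m$ is odd. Hence $\overline C$ has one
generator in each degree and zero differential. Let $x_j$ be an
intersection point of degree $j$. Then $\partial x_j$ is either $0$ or
$(1+\iota)x_{j-1}$, and the first case is excluded since the connecting
homomorphism is injective. This proves Lemma 2.

\medskip

{\sc Proof of Lemma 1.} Let $\Pi'$ be the given subspace. There is a
symmetric Hamiltonian diffeomorphism $\varphi$ of $\C^{N+m}$ with
$\varphi(K)=L\times Q_m$. Cutting off a unitary flow by a radial
function, we obtain a symmetric Hamiltonian diffeomorphism $\psi$ such
that $\psi(\Pi_0)$ coincides with $\Pi'$ in a ball containing
$\varphi(K)$. By (2) for $\Pi=\varphi^{-1}\psi(\Pi_0)$, it suffices to
show that
$$
\dim H\big(\overline{CF}(K,\Pi_0)\big)\ge 2^{N/2}.
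$$

We use the product of the standard structure on $\C^N$ and a regular
invariant structure on $\C^m$. It is regular, and a strip of index $1$
is non-constant in exactly one factor. For the pair $(S^1,\R)$ the
strips of index $1$ are the two half-discs, and they interchange the
generators $1$ and $-1$. Identify the span of $T^N\cap\R^N$ with the
algebra
$$
A=\Z_2[g_1,\dots,g_N]/(g_1^2-1,\dots,g_N^2-1),
$$
where $g_j$ changes the sign of the $j$-th coordinate, and put
$g=g_1\cdots g_N$. Then $CF(K,\Pi_0)=A\otimes C$, and the involution
acts as $g\otimes\iota$. By Lemma 2 the quotient complex is
$\bigoplus_j A\otimes x_j$ with
$$
\partial(a\otimes x_j)=(g_1+\dots+g_N)a\otimes x_j+(1+g)a\otimes x_{j-1}.
$$
Consider $A$ as a complex whose differential is multiplication by
$$
f=g_1+\dots+g_N+1+g .
$$
The maps $a\mapsto\sum_j a\otimes x_j$ and $a\otimes x_j\mapsto a$ are
chain maps, and their composition is the identity of $A$ because $m$ is
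odd. It remains to prove that $\dim H(A,f)=2^{N/2}$.

Put $\xi_j=1+g_j$, so that $\xi_j^2=0$, and let $I$ be the ideal
generated by the $\xi_j$. Since $N$ is even,
$$
f\equiv\sum_{j<l}\xi_j\xi_l \pmod{I^3}.
$$
We regard this quadratic part as an element of
$I^2/I^3=\Lambda^2(I/I^2)$. Its matrix has zeros on the diagonal and
ones elsewhere. For even $N$ the square of this matrix over $\Z_2$ is
the identity, so the quadratic part is non-degenerate.

Every element of $I$ has square zero. Therefore any $N$ elements of $I$
which form a basis of $I/I^2$ can replace the $\xi_j$ as generators,
with the same relations. Write
$$
f=v\xi_1\xi_2+a\xi_1+b\xi_2+c,
$$
where $v,a,b,c$ depend only on $\xi_3,\dots,\xi_N$. Here $v$ is
invertible, $a,b\in I$ and $c\in I^2$. Then
$$
f=\eta_1\eta_2+(c+v^{-1}ab),\qquad
\eta_1=v\xi_1+b,\quad \eta_2=\xi_2+v^{-1}a .
$$
The term in brackets lies in $I^2$, depends only on $\xi_3,\dots,\xi_N$
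and has a non-degenerate quadratic part in these variables. After
renumbering them we can repeat the step. In the end we get generators in
which $f=\eta_1\eta_2+\dots+\eta_{N-1}\eta_N$. So $(A,f)$ is the tensor
product of $N/2$ copies of the complex
$\Z_2[\eta_1,\eta_2]/(\eta_1^2,\eta_2^2)$ with differential
$\eta_1\eta_2$. The homology of this complex has the basis
$\eta_1,\eta_2$. Thus $\dim H(A,f)=2^{N/2}$, which proves Lemma 1.

\section{The lower bound (Theorem 1)}

Let $\Lambda_d$ be the manifold of Lagrangian linear subspaces of
$\C^d$, $d\ge3$, with its $U(d)$-invariant probability measure $d\Pi$.
We write $F_s=F_{0,1/s}$. We need the following inequality of Crofton
type.

\begin{lemma}
Let $Z\subset\C^d\setminus\{0\}$ be a closed Lagrangian submanifold.
Then almost every $\Pi\in\Lambda_d$ is transverse to $Z$, and
$$
\int_{\Lambda_d}\#(Z\cap\Pi)\,d\Pi\le
\frac d\pi\int_0^\infty F_s(Z)\,\frac{ds}{s}. \eqno{(3)}
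$$
For $Z=Q_d$ both sides are equal to $2d$.
\end{lemma}

{\sc Proof.} The manifold $W=\{(z,\Pi):z\in Z\cap\Pi\}$ is a bundle over
$Z$ with fiber $\Lambda_{d-1}$, and $\dim W=\dim\Lambda_d$. We apply the
area formula to the projection $W\to\Lambda_d$.

At a given point of $W$ choose unitary coordinates in which $\Pi=\R^d$
and $z=re_1$. Nearby subspaces are the graphs $\{x+iBx\}$ of real
symmetric matrices $B$. At $B=0$ the invariant density is a constant
multiple of $|\prod_{j\le l}dB_{jl}|$. The tangent space of $W$ consists
of the pairs $(v,B)$ with $v\in T_zZ$ and ${\rm Im}\,v=rBe_1$, and the
fiber corresponds to $v=0$. Hence, up to a constant depending only on
$d$, the Jacobian of the projection equals
$$
r^{-d}\,|\det({\rm Im}\,v_1,\dots,{\rm Im}\,v_d)|,
$$
where $v_1,\dots,v_d$ is an orthonormal basis of $T_zZ$. It vanishes
exactly at the non-transverse intersections, so the first assertion
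follows from Sard's theorem.

Choose the basis so that the first coordinates of $v_2,\dots,v_d$ are
real, and let $v_j'$ be the projection of $v_j$ to $\C^{d-1}$. This
choice does not depend on the subspace $\Pi\ni z$. The determinant is
$$
{\rm Im}(v_1)_1\cdot\det({\rm Im}\,v_2',\dots,{\rm Im}\,v_d').
$$
The vectors $v_2',\dots,v_d'$ are $\omega$-orthogonal and have length at
most $1$. They are either dependent or span a parallelepiped of volume
at most $1$ in a Lagrangian subspace of $\C^{d-1}$. The group $U(d-1)$
is transitive on such subspaces. So the mean absolute value of the
determinant over the fiber is at most a constant depending only on $d$,
and this constant is attained if $iz\in T_zZ$. Thus
$$
\int_{\Lambda_d}\#(Z\cap\Pi)\,d\Pi\le c_d\int_Z|z|^{-d}\,d{\rm vol},
$$
with equality for $Z=Q_d$.

Almost every $\Pi$ is taken to the form (1) by an element of $O(d)$, and
$O(d)$ preserves $Q_d$. So for $Z=Q_d$ the left side is $2d$. The
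integral on the right is then $\pi|S^{d-1}|$, which gives
$c_d=2d/(\pi|S^{d-1}|)$. Finally,
$$
\int_0^\infty F_s(Z)\,\frac{ds}{s}
=\frac{\Gamma(d/2)}{\pi^{d/2}}\int_Z|z|^{-d}\,d{\rm vol}
=\frac{2}{|S^{d-1}|}\int_Z|z|^{-d}\,d{\rm vol}.
$$
This proves Lemma 3.

\medskip

{\sc Proof of Theorem 1.} Let $k$ be even and positive, $m=k^2+1$ and
$d=nk+m$. We apply Lemmas 1 and 3 to
$$
Z=L^k\times Q_m,\qquad L^k=L\times\dots\times L\in\Sym_{nk}.
$$
We have $F_s(Z)=F_s(L)^kF_s(Q_m)$. By the last assertion of Lemma 3,
$$
d\mu_m=F_s(Q_m)\,\frac{ds}{2\pi s}
$$
is a probability measure, and we obtain
$$
2^{nk/2}\le(nk+m)\int_0^\infty F_s(L)^k\,d\mu_m(s). \eqno{(4)}
$$
The density of $\mu_m$ is proportional to $s^{m/2-1}e^{-ms/2}$. So
$\mu_m$ is the distribution of the mean of the squares of $m$
independent standard normal variables. By Chernoff's inequality, for
every $0<\delta<1$ there is $c>0$ such that
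$\mu_m\{|s-1|>\delta\}\le2e^{-cm}$ for all $m$.

The function $s\mapsto F_s(L)$ is continuous. It is bounded by some
constant $D$, since $L$ is compact and $0\notin L$. From (4) we get
$$
2^{nk/2}\le(nk+k^2+1)
\Big(\max_{|s-1|\le\delta}F_s(L)^k+2D^ke^{-ck^2}\Big).
$$
Taking $k$-th roots and letting $k\to\infty$ gives
$\max_{|s-1|\le\delta}F_s(L)\ge2^{n/2}$. Letting $\delta\to0$, we obtain
Theorem 1.

\medskip

Example 1. A linear symplectic map is generated by quadratic
Hamiltonians, which are even. Hence $F(\Phi T^n)\ge2^{n/2}$ for all
$\Phi\in Sp(2n,\R)$. The same bound holds for the inverse image in the
sphere $|z|^2=n$ of any Hamiltonian deformation of the Clifford torus in
$\C P^{n-1}$, since the Hamiltonian lifts to a circle-invariant one.

\section{Tori of small entropy (Theorem 2)}

Let $\Gamma\subset\C\setminus\{0\}$ be a curve with $-\Gamma=\Gamma$. We
consider the Lagrangian surface
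$$
L_\Gamma=\{(\gamma\cos\phi,\gamma\sin\phi):\gamma\in\Gamma,\
0\le\phi<\pi\}\subset\C^2
$$
with area element $|\gamma|\,|d\gamma|\,d\phi$. We write
$\gamma=e^{\sigma+i\alpha}$. Below $C$ denotes absolute constants.

Suppose that $\Gamma$ is a smooth closed polar graph
$|\gamma|=\rho(\alpha)$ enclosing area $2\pi$. Then $L_\Gamma\in\Sym_2$.
Indeed, for $\rho=\sqrt2$ the unitary coordinates $(z_1\pm iz_2)/\sqrt2$
identify $L_\Gamma$ with $T^2$. Linear interpolation between $\rho^2$
and $2$ gives an isotopy of centrally symmetric embedded tori. On the
double cover $\Gamma\times S^1$ the periods of the Liouville form are
the enclosed area and $0$, so this isotopy is exact. The generating
function $h$ on each torus has $\iota$-invariant differential. Hence
$h\circ\iota-h$ is constant, and this constant is zero because
$\iota^2={\rm id}$. So $h$ extends to an even compactly supported
Hamiltonian.

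We need two estimates of $F_{p,t}(L_\Gamma)$. Put
$$
P=|p|/\sqrt t,\qquad \sigma_0=\log(|p|+\sqrt t).
$$

\begin{lemma}
There is a function $\kappa(\sigma)\ge0$, depending only on $|p|$ and
$t$, such that $\int_\R\kappa\,d\sigma=1$ and
$$
F_{p,t}(L_\Gamma)\le\frac12\int_\Gamma\kappa(\sigma)\,
(|d\sigma|+|d\alpha|). \eqno{(5)}
$$
It satisfies $\kappa\le e^{2\sigma}/t$ and $\kappa\le C(1+P)^2$
everywhere, and $\kappa\le Ce^{-2|\sigma-\sigma_0|}$ for
$|\sigma-\sigma_0|\ge1$.
\end{lemma}

{\sc Proof.} After a dilation we may assume $t=1$. Put
$r=|\gamma|=e^\sigma$ and
$I_0(x)=\frac1{2\pi}\int_0^{2\pi}e^{x\cos\phi}d\phi$. Letting $\phi$ run
over $[0,2\pi]$ covers $L_\Gamma$ twice, so
$$
F_{p,1}(L_\Gamma)=\frac12\int_\Gamma re^{-(r^2+P^2)/2}
I_0(|{\rm Re}(\bar\gamma p)|)\,|d\gamma|.
$$
Since $|{\rm Re}(\bar\gamma p)|\le rP$ and
$|d\gamma|\le r(|d\sigma|+|d\alpha|)$, we get (5) with
$$
\kappa=r^2e^{-(r^2+P^2)/2}I_0(rP).
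$$
The integral $\int\kappa\,d\sigma$ is the mass of a shifted standard
Gaussian measure on $\R^2$ in polar coordinates, so it equals $1$.

From $I_0(x)\le e^x$ we have $\kappa\le r^2e^{-(r-P)^2/2}$, which gives
the first two bounds. Note that $r=(1+P)e^{\sigma-\sigma_0}$. If
$\sigma\ge\sigma_0+1$, then $r-P\ge r/2$ and $\kappa\le C/r^2$. If
$\sigma\le\sigma_0-1$, then $P-r\ge(1+P)/2-1$, so
$(1+P)^2e^{-(r-P)^2/2}\le C$. In both cases the last bound follows. This
proves Lemma 4.

\begin{lemma}
If the plane curve $\Gamma$ has entropy at most $2$, then
$F_{p,t}(L_\Gamma)\le2+C/P$.
\end{lemma}

{\sc Proof.} Again let $t=1$. Put $q(\phi)=p_1\sin\phi-p_2\cos\phi$. The
squared distance from $(\gamma\cos\phi,\gamma\sin\phi)$ to $p$ is
$|\gamma-q'|^2+|q|^2$. We use $|\gamma|\le|q'|+|\gamma-q'|$, the
inequality $xe^{-x^2/2}\le e^{-x^2/4}$, and the bounds
$F_{q',1}(\Gamma)\le2$, $F_{q',2}(\Gamma)\le2$. They give
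$$
F_{p,1}(L_\Gamma)\le\frac2{\sqrt{2\pi}}\int_0^\pi
(|q'|+\sqrt2)\,e^{-|q|^2/2}\,d\phi .
$$
The curve $q$ is a centered ellipse with semiaxes $a\ge b\ge0$, where
$a^2+b^2=P^2$. After a shift of $\phi$ we have
$|q|^2=a^2\cos^2\phi+b^2\sin^2\phi$ and $|q'|\le a\sin\phi+b$. The term
$a\sin\phi$ contributes at most $\sqrt{2\pi}$ to the integral. Since
$2|q|^2\ge b^2+a^2\cos^2\phi$, the rest is at most
$$
(b+\sqrt2)e^{-b^2/4}\int_0^\pi e^{-a^2\cos^2\phi/4}\,d\phi\le C/a .
$$
As $a\ge P/\sqrt2$, this proves Lemma 5.

\medskip

{\sc Proof of Theorem 2.} We have
$\lambda(L\times L')\le\lambda(L)\lambda(L')$, and the entropy is
invariant under dilations. So it suffices to construct centrally
symmetric closed polar graphs $\Gamma_R$ with
$\lambda(L_{\Gamma_R})\le2+o(1)$ as $R\to\infty$. We glue them from two
curves.

The first is the hyperbola $E=\{{\rm Re}\,\gamma^2=1\}$. In the first
quadrant it is given by
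$$
\alpha=\alpha_0(\sigma)=\tfrac12\arccos e^{-2\sigma},\qquad\sigma\ge0.
$$
The surface $L_E$ is special Lagrangian [18], hence minimal. By the
monotonicity formula [19], $F_{p,t}(L_E)$ is non-decreasing in $t$. In
(5) the term with $|d\sigma|$ is at most $2$, and the term with
$|d\alpha|$ tends to zero as $t\to\infty$ by dominated convergence. Thus
$\lambda(L_E)\le2$.

The second is Angenent's oval [20]
$$
O_R=\{x+iy:\ \cos x=\cosh y/\cosh R,\ |x|<\pi/2\}.
$$
These closed convex curves form an ancient solution of the curve
shortening flow, with time $-\log\cosh R$. From
$|d\gamma|\le|dy|+|dx|$ we get $F_{w,t}(O_R)\le2+\sqrt{2\pi/t}$ for all
$R$, $w$ and $t$. Applying the monotonicity formula with initial time
tending to $-\infty$, we obtain $\lambda(O_R)\le2$.

In the first quadrant $dx/dy=-\tanh y\cot x$ on $O_R$. Since
$x\cot x<1$ and $\tanh y<y$, both $\sigma$ and $\alpha$ have positive
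derivatives with respect to $y$ for $0<y<R$. Put $S=\log R$. For large
$R$ the part $S/3\le\sigma\le S$ of this arc is an increasing graph
$\alpha=\alpha_1(\sigma)$, and
$$
0\le\pi/2-\alpha_1(\sigma)\le Ce^{-\sigma}. \eqno{(6)}
$$
On $[S/3,9S/10]$ both $x/y$ and $dx/dy$ tend to zero uniformly as
$R\to\infty$. Hence so does $\alpha_1'$, which is the tangent of the
angle between the curve and the radius.

Fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $[0,1/3]$
and $\chi=1$ on $[2/3,1]$. Let $\Gamma_R$ consist of the arc
$$
\alpha(\sigma)=\big(1-\chi(\sigma/S)\big)\alpha_0(\sigma)
+\chi(\sigma/S)\,\alpha_1(\sigma),\qquad0\le\sigma\le S,
$$
and its reflections in the coordinate axes. We have $\alpha'>0$, because
$\alpha_0<\pi/4<\alpha_1$. Near the real axis $\Gamma_R$ coincides with
$E$, and near the imaginary axis with $O_R$. So $\Gamma_R$ is a smooth
closed polar graph. Moreover, $\alpha'=o(1)$ uniformly on
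$[S/10,9S/10]$.

Now take any $p$ and $t$. All the error terms below are uniform in them.
By Lemma 4 the part of $\Gamma_R$ with $|\sigma-\sigma_0|>S/10$
contributes at most $Ce^{-S/5}$ to $F_{p,t}(L_{\Gamma_R})$. For the
remaining part $\Gamma'$ there are three cases.

1) $\sigma_0\le S/5$. Then $\Gamma'\subset E$, and
$F_{p,t}(L_{\Gamma'})\le2$.

2) $S/5\le\sigma_0\le4S/5$. Then $|d\alpha|\le o(1)|d\sigma|$ on the
four arcs of $\Gamma'$, and (5) gives $F_{p,t}(L_{\Gamma'})\le2+o(1)$.

3) $\sigma_0\ge4S/5$. Then $\sigma\ge7S/10$ on $\Gamma'$, so
$\Gamma'\subset O_R$. If $P\ge R^{1/4}$, Lemma 5 gives the bound
$2+CR^{-1/4}$. If $P\le R^{1/4}$, then $\kappa\le CR^{1/2}$, while the
variation of $\alpha$ on $\Gamma'$ is at most $CR^{-7/10}$ by (6). So
(5) gives the bound $2+CR^{-1/5}$.

Therefore $\lambda(L_{\Gamma_R})\le2+o(1)$. The values of the two infima
follow from Theorem 1 and the inequality $F\le\lambda$. This proves
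Theorem 2.

\medskip

Example 2. Let $n$ be odd. Multiplying the tori of Theorem 2 in
$\C^{n-1}$ by the unit circle, whose entropy is $\sqrt{2\pi/e}$, we get
$$
2^{n/2}\le\inf_{L\in\Sym_n}F(L)\le\inf_{L\in\Sym_n}\lambda(L)
\le\sqrt{\pi/e}\;2^{n/2}.
$$

\vskip7mm

{\bf BIBLIOGRAPHY}

\vskip3mm

[1] Colding, T. H., and Minicozzi, W. P. Generic mean curvature flow I;
generic singularities // Ann. of Math. 2012. V. 175. P. 755--833.

[2] Oh, Y.-G. Volume minimization of Lagrangian submanifolds under
Hamiltonian deformations // Math. Z. 1993. V. 212. P. 175--192.

[3] Iriyeh, H., and Ono, H. Almost all Lagrangian torus orbits in
$\C P^n$ are not Hamiltonian volume minimizing // Ann. Global Anal.
Geom. 2016. V. 50. P. 85--96.

[4] Luo, Y., Ma, H., and Yin, J. Oh's volume minimization conjecture for
the Clifford torus in $\C P^2$ // arXiv:2612.24946.

[5] Lee, Y.-I., and Lue, Y.-K. The stability of self-shrinkers of mean
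curvature flow in higher co-dimension // Trans. Amer. Math. Soc. 2015.
V. 367. P. 2411--2435.

[6] Li, J., and Zhang, Y. Lagrangian F-stability of closed Lagrangian
self-shrinkers // J. Reine Angew. Math. 2017. V. 733. P. 1--23.

[7] Evans, C. G., Lotay, J. D., and Schulze, F. Remarks on the
self-shrinking Clifford torus // J. Reine Angew. Math. 2020. V. 765.
P. 139--170.

[8] Mironov, A. E. New examples of Hamilton-minimal and minimal
Lagrangian manifolds in $\C^n$ and $\C P^n$ // Sb. Math. 2004. V. 195.
P. 85--96.

[9] Oh, Y.-G. Second variation and stabilities of minimal Lagrangian
submanifolds in K\"ahler manifolds // Invent. Math. 1990. V. 101.
P. 501--519.

[10] Goldstein, E. Some estimates related to Oh's conjecture for the
Clifford tori in $\C P^n$ // arXiv:math/0311460.

[11] Alston, G. Lagrangian Floer homology of the Clifford torus and real
projective space in odd dimensions // J. Symplectic Geom. 2011. V. 9.
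P. 83--106.

[12] Groh, K., Schwarz, M., Smoczyk, K., and Zehmisch, K. Mean curvature
flow of monotone Lagrangian submanifolds // Math. Z. 2007. V. 257.
P. 295--327.

[13] Neves, A. Singularities of Lagrangian mean curvature flow: monotone
case // Math. Res. Lett. 2010. V. 17. P. 109--126.

[14] Oh, Y.-G. Floer cohomology of Lagrangian intersections and
pseudo-holomorphic disks, I // Comm. Pure Appl. Math. 1993. V. 46.
P. 949--993. Addendum: 1995. V. 48. P. 1299--1302.

[15] Sikorav, J.-C. Some properties of holomorphic curves in almost
complex manifolds // In: Holomorphic Curves in Symplectic Geometry.
Progr. Math. V. 117. Birkh\"auser, Basel, 1994. P. 165--189.

[16] Floer, A., Hofer, H., and Salamon, D. Transversality in elliptic
Morse theory for the symplectic action // Duke Math. J. 1995. V. 80.
P. 251--292.

[17] Khovanov, M., and Seidel, P. Quivers, Floer cohomology, and braid
group actions // J. Amer. Math. Soc. 2002. V. 15. P. 203--271.

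[18] Harvey, R., and Lawson, H. B. Calibrated geometries // Acta Math.
1982. V. 148. P. 47--157.

[19] Huisken, G. Asymptotic behavior for singularities of the mean
curvature flow // J. Differential Geom. 1990. V. 31. P. 285--299.

[20] Angenent, S. B. Shrinking doughnuts // In: Nonlinear Diffusion
Equations and Their Equilibrium States, 3. Birkh\"auser, Boston, 1992.
P. 21--38.

\end{document}
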